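\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prp}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremi}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\OCA}{\mathsf{OCA}}
\newcommand{\MA}{\mathsf{MA}_{\aleph_1}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\cstar}{$\mathrm{C}^*$}
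\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\title{Sakai's question on coronas of simple $\mathrm C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sakai asked whether a simple separable nonunital \cstar-algebra is determined by its corona. We answer this question under the Open Colouring Axiom and Martin's Axiom: every isomorphism between two such coronas comes from an isomorphism between cocompact hereditary subalgebras. In particular the algebras are stably isomorphic, although they need not be isomorphic. We assume neither nuclearity, nor stability, nor the existence of projections. The main step is a theorem of $\ZFC$: Borel isomorphisms between coronas of simple separable \cstar-algebras are algebraically trivial.
\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a separable nonunital \cstar-algebra with multiplier algebra $\cM(A)$. Its \emph{corona} is $\cQ(A)=\cM(A)/A$, and $\pi_A$ denotes the quotient map. The corona records the behaviour of $A$ at infinity, just as $\cQ(C_0(X))=C(\beta X\setminus X)$ ignores every compact part of $X$. A simple algebra has no part that is independent of the rest, so one may hope that little is lost in this case. The following question is attributed to Sakai in Elliott's 1974 article \cite{Ell}; see \cite[\S4.4]{Survey}.

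\begin{question}[Sakai]\label{q:sakai}
Let $A$ and $B$ be simple separable nonunital \cstar-algebras such that $\cQ(A)\cong\cQ(B)$. Are $A$ and $B$ isomorphic?
\end{question}

The answer is positive for stabilisations of UHF algebras (Elliott, \cite{Ell}) and for stabilisations of strongly self-absorbing algebras (Farah and Szab\'o, \cite{FS}). The general question is recorded as open in the recent \cite{Fa26}.

One caveat is needed. Cutting a projection off $A$ leaves the corona unchanged, and it may change the isomorphism class of $A$ (Example~\ref{ex}). The most one can ask for is therefore an isomorphism away from a compact piece. Vignati formalised this in \cite{V}.

\begin{definition}\label{def:trivial}
An isomorphism $\Phi\colon\cQ(A)\to\cQ(B)$ is \emph{algebraically trivial} if there are positive contractions $a\in\cM(A)$ and $b\in\cM(B)$, with $1-a\in A$ and $1-b\in B$, and an isomorphism $\overline{aAa}\to\overline{bBb}$ which extends to a strictly continuous isomorphism $\overline{a\cM(A)a}\to\overline{b\cM(B)b}$ lifting $\Phi$.

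We say that $\Phi$ is \emph{Borel} if the set of pairs of contractions $(x,y)\in\cM(A)\times\cM(B)$ with $\Phi(\pi_A(x))=\pi_B(y)$ is Borel for the strict topologies.
\end{definition}

Under the Continuum Hypothesis $\CH$, the corona of each simple separable nonunital algebra has automorphisms which are not Borel (\cite{CF}). Under the Open Colouring Axiom $\OCA$ and Martin's Axiom $\MA$, all isomorphisms between coronas of separable algebras are Borel (\cite{V}, building on \cite{Fa11} and \cite{MV}). Vignati and Yilmaz extended this in \cite{VY} to a description of all $^*$-homomorphisms, their noncommutative weak Extension Principle.

These results do not address Sakai's question, since a Borel isomorphism only produces approximate isomorphisms between pieces of $A$ and $B$. Whether Borel isomorphisms are algebraically trivial is Question A(b) of \cite{V}, and it is set aside in \cite{VY}. The known positive answers concern the Calkin algebra (\cite{Fa11}, \cite{CF}), abelian algebras (\cite{V}), and certain reduced products (\cite{MV}, \cite{V}; see \cite{AFT} for recent progress). The noncommutative cases rest on Ulam stability, that is, on perturbing each approximate isomorphism to a true one. We show that for simple algebras no such perturbation is needed.

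\begin{theoremi}\label{thm:borel}
Let $A$ and $B$ be simple separable nonunital \cstar-algebras. Every Borel isomorphism $\cQ(A)\to\cQ(B)$ is algebraically trivial.
\end{theoremi}

Under forcing axioms this tells exactly when two such coronas are isomorphic.

\begin{theoremi}\label{thm:sakai}
Assume $\OCA$ and $\MA$, and let $A$ and $B$ be simple separable nonunital \cstar-algebras. Every isomorphism $\cQ(A)\to\cQ(B)$ is algebraically trivial, and the following are equivalent:
\begin{enumerate}
\item $\cQ(A)\cong\cQ(B)$;
\item there are a \cstar-algebra $L$ and a projection $P\in\cM(L)$ such that $A\cong PLP$, $B\cong(1-P)L(1-P)$, and the images of $P$ and $1-P$ in $\cQ(L)$ are Murray--von Neumann equivalent.
\end{enumerate}
When these conditions hold, $A\otimes\cK\cong B\otimes\cK$.
\end{theoremi}

One step of our proof resembles the mechanism behind Theorem 2 of \cite{VY}. There, a homomorphism is first controlled on sparse sequences of pieces of $A$. If $A$ is stable, each piece can be moved into the controlled region by Cuntz comparison, and the control spreads to the whole corona. In a simple algebra with a bounded trace this move is impossible, since the pieces near infinity have small trace. However, each piece still fits into \emph{finitely many copies} of any region near infinity. We make this move infinitely often, each time into a region where the error is smaller, and we obtain an exact imprimitivity bimodule in the limit.

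The number of copies is unbounded, so the estimates must hold for matrices of all sizes. To achieve this we first make the local liftings linear, and then use a universal distance inequality for commutants. For arbitrary algebras we derive that inequality from the strong Kadison--Kastler theorem in the recent preprint \cite{OAI}. This is the only unrefereed input to the proofs, and it is not needed when $A$ and $B$ are nuclear or $\mathcal Z$-stable (Remark~\ref{rem:input}).

In \S\ref{S.lift} we extract a single asymptotic lifting from a Borel isomorphism, and \S\ref{S.tools} contains the perturbation lemmas. Theorem~\ref{thm:borel} is proved in \S\ref{S.proof}. The article ends with Theorem~\ref{thm:sakai} and its limits (\S\ref{S.sakai}).

\section{Asymptotic liftings}\label{S.lift}

In this section $A$ and $B$ are separable and nonunital, and $\Phi\colon\cQ(A)\to\cQ(B)$ is a Borel isomorphism.

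\begin{notation}
Fix an approximate identity $(e_n)$ of positive contractions for $A$ with $e_{n+1}e_n=e_n$, and a similar one $(e_n^B)$ for $B$. The \emph{tails} of $A$ are the nonzero hereditary subalgebras
\[
A[n]=\{a\in A\mid e_na=ae_n=0\}.
\]
A bounded sequence in $A$ is \emph{null} if it converges strictly to $0$. Up to an error vanishing in norm, a null sequence of contractions consists of contractions $a_j\in A[n_j]$ with $n_j\to\infty$.

A statement holds \emph{for sparse subsequences} if there is $g\colon\N\to\N$ such that it holds for each increasing sequence of indices with $j_{k+1}\geq g(j_k)$ for all $k$. Finitely many such statements can be arranged at once, and each infinite set of indices contains a sequence as sparse as we wish.
\end{notation}

Let $(x_j)$ and $(y_j)$ be null. For sparse subsequences, a summable perturbation makes terms with different indices orthogonal. Hence the following sums converge strictly, and
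\begin{equation}\label{eq:sparse}
\begin{gathered}
\Big\lVert\pi_A\Big(\sum_k x_{j_k}\Big)\Big\rVert=\limsup_k\norm{x_{j_k}},\\
\pi_A\Big(\sum_k x_{j_k}\Big)\pi_A\Big(\sum_k y_{j_k}\Big)=\pi_A\Big(\sum_k x_{j_k}y_{j_k}\Big).
\end{gathered}
\end{equation}

In \cite{V} and \cite{VY} each sparse sequence of intervals receives its own coordinatewise lifting. We need one map which serves all of them. The proof is a variant of the method of stabilisers (see \cite[\S3]{Fa00}).

\begin{prp}\label{prop:lift}
There is a map $\varphi\colon A_{\leq1}\to B_{\leq1}$ such that, for every null sequence of contractions $(a_j)$, the sequence $(\varphi(a_j))$ is null and for sparse subsequences
\begin{equation}\label{eq:lift}
\Phi\Big(\pi_A\Big(\sum_k a_{j_k}\Big)\Big)=\pi_B\Big(\sum_k\varphi(a_{j_k})\Big).
\end{equation}
\end{prp}

\begin{proof}
Let $S_n\ni0$ be a countable dense subset of the unit ball of $A[n]$ such that each $d\in S_n$ satisfies $e_kd=de_k=d$ for some $k\geq n$. Write $k(n,d)$ for the least such $k$. Let $X=\prod_nS_n$, with discrete factors. For $x\in X$, say that $x_m$ \emph{reaches} $n$ if $m<n\leq k(m,x_m)$. Let $\sigma(x)$ be the sum of the entries $x_n$ such that no $x_m$ reaches $n$. These entries are orthogonal, so $\sigma\colon X\to\cM(A)_{\leq1}$ is well defined and strictly continuous. Changing finitely many entries of $x$ changes $\sigma(x)$ by an element of $A$.

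By the Jankov--von Neumann theorem (\cite[18.1]{Ke}) there is a Baire measurable $F\colon X\to\cM(B)_{\leq1}$ with $\pi_B(F(x))=\Phi(\pi_A(\sigma(x)))$. It is continuous on a dense $G_\delta$ set $G$, which we may take invariant under finite changes.

For a finite initial sequence $h$, let $x^h$ be $x$ with its first entries replaced by $h$. Since $F(x^h)-F(x)\in B$, for each $\varepsilon>0$ the increasing relatively closed sets
\[
G_N(h,\varepsilon)=\{x\in G\mid\norm{(1-e_N^B)(F(x^h)-F(x))}\leq\varepsilon\},\qquad N\in\N,
\]
cover $G$. By the Baire category theorem there is $t\in G$ which, for all $h$ and all rational $\varepsilon>0$, belongs to the relative interior of some $G_N(h,\varepsilon)$.

Let $m(n)$ be the least $m$ such that $t_m$ reaches $n$, or $m(n)=n$ if there is none. Then $m(n)\to\infty$. For $d\in S_n$, put $I(n,d)=[m(n),k(n,d)]$. Let $t^-$ be $t$ with the entries in $I(n,d)$ set to $0$, and let $t^+$ be $t^-$ with $d$ placed in position $n$. Then $\sigma(t^+)-\sigma(t^-)=d$, so
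\[
\alpha(n,d)=F(t^+)-F(t^-)\in B.
\]
As $n\to\infty$ the points $t^\pm$ tend to $t$, uniformly in $d$. Thus $\alpha(n,d)\to0$ strictly.

Consider pairs $(n_k,d_k)$ whose intervals $I(n_k,d_k)$ are disjoint and increasing. Let $t^\pm_{(k)}$ be the result of making the corresponding changes to $t$ for all indices below $k$, and let $t^\pm_{(\infty)}$ be the limits. Then $\sigma(t^+_{(\infty)})-\sigma(t^-_{(\infty)})=\sum_kd_k$. Put $\Delta_k=F(t^+_{(k)})-F(t^-_{(k)})\in B$. We claim that, if $n_k$ is large enough in terms of the earlier pairs, then
\begin{equation}\label{eq:second}
\norm{\Delta_{k+1}-\Delta_k-\alpha(n_k,d_k)}\leq5\cdot2^{-k}.
\end{equation}

Choose initial sequences $h^\pm$ with $t^\pm_{(k)}=t^{h^\pm}$, and choose $N$ such that $t$ is interior to both sets $G_N(h^\pm,2^{-k})$. For large $n_k$, the points $t^\pm$ associated to $(n_k,d_k)$ lie in both sets, and $t^\pm_{(k+1)}=(t^\pm)^{h^\pm}$. After multiplication by $1-e^B_N$ on the left, $F(t^\pm_{(k+1)})$ is within $2^{-k}$ of $F(t^\pm)$, and $F(t^\pm_{(k)})$ is within $2^{-k}$ of $F(t)$. This part of the element in \eqref{eq:second} therefore has norm at most $4\cdot2^{-k}$. Its product with $e_N^B$ tends to $0$ as $n_k\to\infty$, by continuity of $F$ on $G$. This proves the claim.

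Write $G=\bigcap_iO_i$ with each $O_i$ open. Since $t^\pm_{(k)}\in G$, taking $n_k$ large also forces $t^\pm_{(\infty)}\in O_0\cap\dots\cap O_k$. So, if $(n_k)$ grows fast enough, $t^\pm_{(\infty)}\in G$ and $\Delta_k$ converges strictly to $F(t^+_{(\infty)})-F(t^-_{(\infty)})$. By \eqref{eq:second}, $\sum_k\alpha(n_k,d_k)$ then lifts $\Phi(\pi_A(\sum_kd_k))$.

For a nonzero contraction $a$, the number $w(a)=\inf\{2^{-n}+\norm{a-d}\mid n\in\N,\ d\in S_n\}$ is positive. Choose $(n,d)$ with $2^{-n}+\norm{a-d}\leq2w(a)$ and let $\varphi(a)=\alpha(n,d)$. Let $\varphi(0)=0$. Along a null sequence $w(a_j)\to0$, and only finitely many choices of earlier terms lie below a given index. Thus \eqref{eq:lift} holds for sparse subsequences.

Finally, \eqref{eq:sparse} and \eqref{eq:lift} give $\norm{\varphi(a_j)}-\norm{a_j}\to0$. We may therefore divide $\varphi(a)$ by $\max(1,\norm{\varphi(a)})$ to make it a contraction.
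\end{proof}

\begin{definition}
Let $C$ and $D$ be \cstar-algebras. A map $\theta\colon C_{\leq1}\to D_{\leq1}$ is a \emph{$\delta$-embedding} if
\[
\theta(xy)-\theta(x)\theta(y),\quad\theta(x^*)-\theta(x)^*,\quad\theta(\lambda x+\mu y)-\lambda\theta(x)-\mu\theta(y),\quad\norm{\theta(x)}-\norm x
\]
have norm at most $\delta$ whenever $x$, $y$, $\lambda x+\mu y$ are contractions and $|\lambda|,|\mu|\leq1$.
\end{definition}

Fix $\varphi$ as in Proposition~\ref{prop:lift}, and fix the corresponding map $\psi$ for the Borel isomorphism $\Phi^{-1}$.

\begin{corollary}\label{cor:lift}
The following statements hold, and so do their analogues for $\psi$.
\begin{enumerate}
\item For every $\delta>0$, $\varphi$ is a $\delta$-embedding on some tail of $A$.
\item Let $(a_j)$ and $(a_j')$ be null sequences of contractions with $\norm{a_j-a'_j}\to0$. Then $\norm{\varphi(a_j)-\varphi(a_j')}\to0$ and $\norm{\psi(\varphi(a_j))-a_j}\to0$.
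\item Let $x\in\cM(A)$ and $y\in\cM(B)$ be contractions with $\Phi(\pi_A(x))=\pi_B(y)$. Then $\norm{\varphi(xa_j)-y\varphi(a_j)}\to0$ for every null sequence of contractions $(a_j)$.
\end{enumerate}
\end{corollary}

\begin{proof}
A failure of any of these statements is witnessed by finitely many null sequences along which a defect stays bounded below. We may assume that the scalars and norms involved converge. Sum along a sparse subsequence. By \eqref{eq:sparse} and \eqref{eq:lift}, the defect persists in the corona. This contradicts the fact that $\Phi$ is a $^*$-isomorphism.
\end{proof}

\section{Linearisation and near inclusions}\label{S.tools}

In this section $x\approx y$ means that $\norm{x-y}$ is at most an absolute constant times $\delta$. The conclusions are trivial unless $\delta$ is small, so we assume that it is.

The first lemma gives a linear approximate left inverse to a $\delta$-embedding. It combines excision (\cite{AAP}) with averaging over a compact group. The averaging goes back to Kazhdan (\cite{Ka}), was applied to matrix algebras in \cite{Fa11}, and is used here in a dilated form similar to that of \cite{DOT}.

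\begin{lemma}\label{lem:linear}
Let $C\subseteq\cB(H)$ be an irreducible \cstar-algebra and let $\theta\colon C_{\leq1}\to D_{\leq1}$ be a $\delta$-embedding. There is a completely positive contraction $\Theta\colon D\to\cB(H)$ such that $\Theta(\theta(c))\approx c$ for every contraction $c\in C$.
\end{lemma}

\begin{proof}
Represent $D$ faithfully on $K$. Fix a finite set $S\subseteq C_{\leq1}$ and a nonzero finite-dimensional $F\subseteq H$, with projection $P$. It suffices to find a contraction $V\colon F\to K$ with $V^*\theta(c)V\approx PcP$ for $c\in S$. A point-weak$^*$ cluster point of the maps $\Ad V^*$, as $S$ and $F$ increase, is then as required.

\emph{Excision.} Let $N=\{c\in C\mid cP=Pc\}$. By Kadison's transitivity theorem the restriction map $N\to\cB(F)$ is onto. Let $I$ be its kernel, and let $s\colon\cB(F)\to N$ be a completely positive contractive section. Let $(u_i)$ be an approximate identity for $I$ which is quasicentral in $N$, and put $z_i=(1-u_i)s(1)(1-u_i)$. This is a positive element of norm one. Uniformly over contractions $x,y\in\cB(F)$, the elements
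\[
[z_i,s(x)],\qquad(s(x)s(y)-s(xy))z_i,\qquad s(1)z_i-z_i
\]
tend to $0$.

We also have $z_i(c-s(PcP))z_i\to0$ for $c\in C$. Indeed, $c'=c-s(PcP)$ satisfies $Pc'P=0$. Transitivity on $F+c'F$ gives $c''\in C$ with $c''P=c'P$ and $Pc''=0$. Both $(c'-c'')^*(c'-c'')$ and $c''c''^*$ belong to $I$, so $(c'-c'')z_i\to0$ and $z_ic''\to0$.

Fix a large $i$, and let $Z=\theta(z_i^{1/2})^*\theta(z_i^{1/2})$ and $f=\theta\circ s$. Then $Z$ is a positive contraction with $\norm Z\approx1$, and $f$ is approximately linear and $^*$-preserving. For contractions $x,y\in\cB(F)$ and $c\in S$,
\[
f(x)Z\approx Zf(x),\quad f(x)f(y)Z\approx f(xy)Z,\quad f(1)Z\approx Z,\quad Z\theta(c)Z\approx Zf(PcP)Z.
\]

\emph{Averaging.} Let $G$ be the unitary group of $F$, with its Haar measure. Rounding to a finite $\delta$-net changes $f$ on $G$ by $O(\delta)$, so we may assume that $f$ is Borel on $G$. Define $W\colon K\to L^2(G,K)$ by $(W\xi)(h)=f(h)Z\xi$, and let $(\lambda(g)\zeta)(h)=\zeta(hg)$. Then
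\[
W^*W\approx Z^2,\qquad\lambda(g)W\approx Wf(g),\qquad Wf(g)f(g)^*\approx W.
\]
Hence $T=\int\lambda(g)WW^*\lambda(g)^*\,dg$ satisfies $T\approx WW^*$ and $\norm T\approx1$. The spectral subspace of $T$ for $[\norm T-\delta,\norm T]$ is nonzero and invariant under $\lambda$. Choose an irreducible subspace $F'$ of it, and let $R$ be the restriction of $W^*$ to $F'$. We get
\[
R^*R\approx1,\qquad f(g)R\approx R\lambda(g),\qquad Z^2R\approx R.
\]
Since $\norm{(1+Z)^{-1}}\leq1$, also $ZR\approx R$.

We check that $F'$ carries the standard representation of $G$. Let $\zeta\in F'$ be a unit weight vector for the diagonal torus, of weight $(m_1,\dots,m_k)$. Put $\omega(x)=\langle f(x)R\zeta,R\zeta\rangle$. For diagonal $g\in G$ we have $\prod_lg_{ll}^{m_l}\approx\omega(g)$. Let $E_l$ be the $l$-th diagonal matrix unit. Uniformly in $t\in\mathbb T$,
\[
t^{m_1+\dots+m_k}\approx t\,\omega(1),\qquad t^{m_l}\approx\omega(1-E_l)+t\,\omega(E_l).
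\]
Comparing Fourier coefficients gives $\sum_lm_l=1$ and $m_l\in\{0,1\}$. The highest weight of $F'$ is thus $(1,0,\dots,0)$.

Let $J\colon F\to F'$ be a unitary with $\lambda(g)J=Jg$, and let $V=RJ$. Each contraction $x\in\cB(F)$ is the mean of two unitaries, so $f(x)V\approx Vx$. For $c\in S$,
\[
V^*\theta(c)V\approx V^*Z\theta(c)ZV\approx V^*f(PcP)V\approx PcP.\qedhere
\]
\end{proof}

The \emph{Kadison--Kastler distance} between two algebras on one Hilbert space is the Hausdorff distance between their unit balls. We quote the following.

\begin{theorem}[\cite{OAI}]\label{thm:KK}
For every $\varepsilon>0$ there is $\eta>0$ with the following property. If $M$ and $N$ are unital von Neumann algebras on a common Hilbert space at Kadison--Kastler distance less than $\eta$, then $uMu^*=N$ for some unitary $u$ with $\norm{u-1}<\varepsilon$.
\end{theorem}

We use it only through the next inequality, which is a form of Kadison's similarity conjecture (see \cite{Ki}). The link between that conjecture and perturbations is due to \cite{CCSSWW}; we give the short deduction.

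\begin{lemma}\label{lem:dist}
There is a constant $\kappa$ such that, for every \cstar-algebra $C\subseteq\cB(K)$ and every $x\in\cB(K)$,
\[
\dist(x,C')\leq\kappa\sup\{\norm{[x,c]}\mid c\in C_{\leq1}\}.
\]
\end{lemma}

\begin{proof}
By Kaplansky's theorem, and up to changing $\kappa$, it suffices to treat unital von Neumann algebras and self-adjoint $x$. If the lemma fails, there are von Neumann algebras $M_n$ and self-adjoint $x_n$ with $\norm{x_n}=\dist(x_n,M_n')=1$ whose commutators with the unit ball of $M_n$ tend uniformly to $0$.

Let $w_n=\exp(ix_n)$. Theorem~\ref{thm:KK} gives unitaries $u_n$ such that $\norm{u_n-1}\to0$ and $u_nw_n$ normalises $M_n$. The resulting automorphisms of $M_n$ approach the identity in norm. By the Kadison--Ringrose theorem (\cite{KR}), for large $n$ they are implemented by unitaries $v_n\in M_n$ with $\norm{v_n-1}\to0$. Now $v_n^*u_nw_n$ is a unitary in $M_n'$ whose distance from $w_n$ tends to $0$. Taking logarithms, we get $\dist(x_n,M_n')\to0$, a contradiction.
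\end{proof}

The \emph{support} of a \cstar-algebra of operators is the projection onto its essential subspace.

\begin{lemma}\label{lem:proj}
Let $\rho\colon A\to\cB(K)$ be a representation of a simple \cstar-algebra, and let $C\subseteq A$ be a nonzero hereditary subalgebra. Let $z$ and $p$ be the supports of $\rho(A)$ and $\rho(C)$.
\begin{enumerate}
\item $\norm{yp}=\norm y$ for all $y\in\rho(A)'z$.
\item If $Q$ is a projection with $\norm{[Q,\rho(c)]}\leq\delta$ for all $c\in C_{\leq1}$, then there is a projection $Q'\in\rho(A)'z$ with $Qp\approx Q'p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=\rho(A)''$. The weak closure of $\rho(C)$ is $pMp$, and by simplicity $z$ is the central support of $p$. So $y\mapsto yp$ is an isomorphism of $M'z$ onto $M'p$, the commutant of $\rho(C)$ on $pK$. This gives (1).

For (2), note that $\norm{[Q,p]}\leq\delta$. Thus $x=pQp$ satisfies $x\approx Qp$ and $x^2\approx x$, and it almost commutes with $\rho(C_{\leq1})$. By Lemma~\ref{lem:dist} and functional calculus, $x$ is within $O(\delta)$ of a projection in $M'p$.
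\end{proof}

The last lemma adapts Christensen's argument for amplifying near inclusions (\cite{Ch80}). When an operator multiplies a matrix, it acts diagonally.

\begin{lemma}\label{lem:complete}
Let $C\subseteq\cB(K)$ and $D\subseteq\cB(H)$ be \cstar-algebras, and let $U\colon K\to H$ be a contraction. Suppose that for each $c\in C_{\leq1}$ there is $d\in D_{\leq1}$ such that
\[
Uc\approx dU,\qquad cU^*\approx U^*d,\qquad(1-UU^*)d\approx0.
\]
Then for every contractive rectangular matrix $x$ over $C$ there is a matrix $x'$ over $D$ with $UxU^*\approx x'$. The constant does not depend on the size of $x$.
\end{lemma}

\begin{proof}
We may assume that $x\in M_k(C)$. Consider the \cstar-algebra on $K\oplus H$ generated by $C$, $D$, $U$ and the two coordinate projections. Pass to its universal representation with infinite multiplicity, keeping the same notation. The hypotheses persist. By the Hahn--Banach theorem it now suffices to approximate $UxU^*$ from the weak closure of $M_k(D)$.

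Let $y\in D'\subseteq\cB(H)$ be a contraction. For $c$ and $d$ as in the statement,
\[
U^*yUc\approx U^*ydU=U^*dyU\approx cU^*yU.
\]
By Lemma~\ref{lem:dist}, $U^*yU$ is within $O(\delta)$ of $C'$. Hence $[U^*yU,x]\approx0$.

Also $(1-UU^*)yUc\approx(1-UU^*)dyU\approx0$. Letting $c$ run through an approximate identity, we obtain $(1-UU^*)yUx\approx0$. The same holds for $y^*$ and $x^*$. Therefore
\[
yUxU^*\approx UU^*yUxU^*\approx UxU^*yUU^*\approx UxU^*y.
\]
Lemma~\ref{lem:dist}, applied to $1_k\otimes D'$, gives $x''\in M_k(D'')$ with $UxU^*\approx x''$.

Let $q$ be the support of $D$. Since $(1-q)Uc\approx0$ for all $c\in C_{\leq1}$, we have $UxU^*\approx qx''q$. The latter belongs to the weak closure of $M_k(D)$.
\end{proof}

\section{Proving algebraic triviality}\label{S.proof}

This section is devoted to the following more precise form of Theorem~\ref{thm:borel}.

\begin{theorem}\label{thm:precise}
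Let $A$ and $B$ be simple separable nonunital \cstar-algebras, and let $\Phi\colon\cQ(A)\to\cQ(B)$ be a Borel isomorphism. There are a \cstar-algebra $L$ having $A$ and $B$ as complementary corners, and a partial isometry $\bar v\in\cQ(L)$, such that
\[
\bar v^*\bar v=1_{\cQ(A)},\qquad\bar v\bar v^*=1_{\cQ(B)},\qquad\Phi(x)=\bar vx\bar v^*\quad\text{for }x\in\cQ(A).
\]
Moreover, $\Phi$ is algebraically trivial.
\end{theorem}

\begin{notation}
We fix $A$, $B$ and $\Phi$, together with the maps $\varphi$ and $\psi$ from \S\ref{S.lift}. We let $B$ act irreducibly on a Hilbert space $H$. We write $x\approx_my$ if $\norm{x-y}$ is at most an absolute constant times $2^{-m}$.
\end{notation}

\begin{lemma}\label{lem:tails}
There are tails $A_m=A[i_m]$ and $B_m=B[j_m]$, with strictly increasing indices, representations $\rho_m\colon A\to\cB(K_m)$, and isometries $V_m\colon H\to K_m$ with the following properties.
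\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} For each contraction $a\in A_m$ there is a contraction $b\in B_m$ with $\varphi(a)\approx_mb$.
\item\label{T2} For each contraction $b\in B_{m+1}$ there is a contraction $a\in A_m$ with $\varphi(a)\approx_mb$.
\item\label{T3} For each contraction $a\in A_m$ we have $\rho_m(a)V_m\approx_mV_m\varphi(a)$ and $\varphi(a^*)\approx_m\varphi(a)^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta=4^{-m}$, and choose a tail $C$ of $B$ on which $\psi$ is a $\delta$-embedding. As $C$ is hereditary, it acts irreducibly on $\overline{CH}$. Lemma~\ref{lem:linear} gives a completely positive contraction $\Theta\colon A\to\cB(H)$ with $\norm{\Theta(\psi(b))-b}=O(\delta)$ for $b\in C_{\leq1}$.

By Corollary~\ref{cor:lift}, for each contraction $a$ in a far enough tail of $A$ there is $b\in C_{\leq1}$ with $\norm{b-\varphi(a)}\leq\delta$ and $\norm{\psi(b)-a}\leq\delta$. On such a tail, $\norm{\Theta(a)-\varphi(a)}=O(\delta)$. We may also assume that $\varphi$ is a $\delta$-embedding there.

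Extend $\Theta$ unitally to the unitisation of $A$, and dilate it as $\Theta=V_m^*\rho_m(\cdot)V_m$ with $V_m$ an isometry. Then
\[
|\rho_m(a)V_m-V_m\varphi(a)|^2=\Theta(a^*a)-\Theta(a)^*\varphi(a)-\varphi(a)^*\Theta(a)+\varphi(a)^*\varphi(a)
\]
has norm $O(4^{-m})$. Hence \ref{T3} holds on every far enough tail.

Now choose $B_0,A_0,B_1,A_1,\dots$ in this order. Given $B_m$, condition \ref{T1} holds for far enough $A_m$, since $\varphi$ preserves null sequences. Given $A_m$, condition \ref{T2} holds for far enough $B_{m+1}$, by Corollary~\ref{cor:lift}(2) for $\varphi$ and $\psi$.
\end{proof}

The next step places all these dilations in one representation and aligns them.

\begin{lemma}\label{lem:U}
There are a faithful nondegenerate representation $A\subseteq\cB(K)$ and contractions $U_m\colon K\to H$ with the following properties, where $p_m$ is the support of $A_m$.
\begin{enumerate}[label=(U\arabic*)]
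\item\label{U1} For each contraction $a\in A_m$,
\[
U_ma\approx_m\varphi(a)U_m,\qquad aU_m^*\approx_mU_m^*\varphi(a),\qquad(1-U_mU_m^*)\varphi(a)\approx_m0.
\]
\item\label{U2} $U_m^*U_mp_m\approx_mp_m$.
\item\label{U3} $U_{m+1}p_{m+1}\approx_mU_mp_{m+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho=\bigoplus_m\rho_m$, so that the isometries $V_m$ have orthogonal ranges. For now, let $p_m$ be the support of $\rho(A_m)$ and let $z$ be that of $\rho(A)$.

By \ref{T3}, for $i,j\in\{m,m+1\}$ the operator $V_iV_j^*$ commutes with the contractions in $\rho(A_{m+1})$ up to $O(2^{-m})$. So does the projection
\[
Q_m=\tfrac12(V_m-V_{m+1})(V_m-V_{m+1})^*,
\]
which satisfies $(1-2Q_m)V_{m+1}=V_m$. Lemma~\ref{lem:proj} yields a self-adjoint unitary $c_m\in\rho(A)'$ with $p_{m+1}c_mV_{m+1}\approx_mp_{m+1}V_m$. The isometries $W_m=c_0\cdots c_{m-1}V_m$ still satisfy \ref{T3}, and
\begin{equation}\label{eq:W}
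p_{m+1}W_{m+1}\approx_mp_{m+1}W_m.
\end{equation}

Lemma~\ref{lem:proj} also gives projections $P_m\in\rho(A)'z$ with $P_mp_m\approx_mW_mW_m^*p_m$. By \eqref{eq:W} and Lemma~\ref{lem:proj}(1),
\[
\norm{P_{m+1}-P_m}=\norm{p_{m+1}(P_{m+1}-P_m)p_{m+1}}=O(2^{-m}).
\]
Thus $(P_m)$ converges in norm to a projection $P\in\rho(A)'z$, and $Pp_m\approx_mW_mW_m^*p_m$.

Let $K$ be the range of $P$, and let $U_m$ be the restriction of $W_m^*$ to $K$. Conditions \ref{U2} and \ref{U3} and the first two parts of \ref{U1} are immediate. For the last part,
\[
W_m^*(1-P)W_m\varphi(a)\approx_mW_m^*(1-P)\rho(a)W_m\approx_mW_m^*(1-W_mW_m^*)\rho(a)W_m=0.
\]
On far tails $\varphi$ is almost isometric, so this estimate shows that $P\neq0$. Since $A$ is simple, it acts faithfully on $K$.
\end{proof}

We record three consequences. Here matrices and columns are finite, of arbitrary size.
\begin{enumerate}[label=(M\arabic*)]
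\item\label{M1} If $x$ is a contractive matrix over $A_m$, then $U_mxU_m^*\approx_mx'$ for some matrix $x'$ over $B$.
\item\label{M2} If $x$ is a contractive matrix over $B_{m+1}$, then $U_m^*xU_m\approx_mx'$ for some matrix $x'$ over $A$.
\item\label{M3} If $l\geq m$ and $y$ is a contractive column over $\overline{A_lA}$, then $dU_my\approx_mU_my$ for some contraction $d\in B_l$.
\end{enumerate}
Statement \ref{M1} is Lemma~\ref{lem:complete} for $U_m$, using \ref{U1}. Statement \ref{M2} is the same lemma for $U_m^*$, using \ref{T2}, \ref{U1} and \ref{U2}. For \ref{M3}, take a positive contraction $u\in A_l$ with $uy\approx_my$, and use \ref{T1} to choose $d\approx_l\varphi(u)$.

\begin{definition}
An \emph{$m$-pair} consists of a column $b$ over $\overline{B_{m+1}B}$ and a column $y$ over $\overline{A_{m+1}A}$, of equal height. Its \emph{value} is
\[
b^*U_my=\sum_ib_i^*U_my_i\in\cB(K,H).
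\]
Let $E$ be the norm closure of the set of all norm limits $\lim_mb_{(m)}^*U_my_{(m)}$, where $(b_{(m)},y_{(m)})$ is an $m$-pair and the columns are bounded uniformly in $m$.
\end{definition}

\begin{lemma}\label{lem:bimodule}
$E$ is a linear space with $BE\subseteq E$, $EA\subseteq E$, $E^*E\subseteq A$ and $EE^*\subseteq B$.
\end{lemma}

\begin{proof}
Sums correspond to concatenation of columns. The module properties hold because the entries range over right ideals. If $(b,y)$ and $(b',y')$ are $m$-pairs, then
\[
(b^*U_my)^*(b'^*U_my')=y^*\big(U_m^*\,bb'^*\,U_m\big)y',
\]
and $bb'^*$ is a matrix over $B_{m+1}$. For bounded pairs, \ref{M2} shows that the distance from this operator to $A$ tends to $0$ with $m$. Hence $E^*E\subseteq A$. In the same way, \ref{M1} gives $EE^*\subseteq B$.
\end{proof}

The following lemma shows that $E$ is large. It is here that a piece of $A$ is moved into finitely many copies of a far tail.

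\begin{lemma}\label{lem:large}
For each contraction $a\in A_{m+1}$ there is $t\in B_{m+1}E$ with $t\approx_mU_ma$.
\end{lemma}

\begin{proof}
We first show that the value of each $m$-pair $(b,y)$ of contractions is within $O(2^{-m})$ of the value of an $(m+1)$-pair of contractions.

For a column $w$ over $A_{m+2}A_{m+1}$ and $\varepsilon>0$, consider the contractive column $z=w(\varepsilon+w^*w)^{-1/2}$. Since $A_{m+1}$ is simple, the elements $z^*z$ obtained in this way contain an approximate identity for $A_{m+1}$. Fix one with $z^*zy\approx_my$. The entries of $z$ lie in $A_{m+1}\cap\overline{A_{m+2}A}$.

By \ref{M1} and \ref{M3}, and after rescaling, there is a contractive column $c$ over $B_{m+2}B$ with $c\approx_mU_mzU_m^*$. By \ref{U3} and \ref{U2},
\[
c^*U_{m+1}z\approx_mU_mz^*U_m^*U_mz\approx_mU_mz^*z.
\]
The columns $b'=(c_jb_i)_{i,j}$ and $y'=(z_jy_i)_{i,j}$ are contractions, and they form an $(m+1)$-pair. Its value is
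\[
b'^*U_{m+1}y'=b^*(c^*U_{m+1}z)y\approx_mb^*U_mz^*zy\approx_mb^*U_my.
\]

Iterating this step produces a Cauchy sequence of values. The value of any $m$-pair of contractions is therefore within $O(2^{-m})$ of $E$.

Given $a$, use \ref{M3} to find a contraction $d\in B_{m+1}$ with $dU_ma\approx_mU_ma$. Since $(d^*,a)$ is an $m$-pair, there is $t_0\in E$ with $t_0\approx_mU_ma$. Let $t=dt_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
By Lemma~\ref{lem:bimodule},
\[
L=\begin{pmatrix}A&E^*\\E&B\end{pmatrix}\subseteq\cB(K\oplus H)
\]
is a \cstar-algebra, with approximate identity $(e_n\oplus e_n^B)$. We identify $\cM(A)$ and $\cM(B)$ with the diagonal corners of $\cM(L)$, and similarly for the coronas.

Let $g_m=e_{i_{m+1}+1}$ and $q_m=g_{m+1}-g_m$. Then $q_m$ is a positive contraction in $A_{m+1}$. By Lemma~\ref{lem:large}, choose $t_m\in B_{m+1}E$ with $t_m\approx_mU_mq_m^{1/2}$. For $n\leq l$,
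\[
\sum_{m=n}^l(U_m-U_n)q_m=\sum_{j=n}^{l-1}(U_{j+1}-U_j)(g_{l+1}-g_{j+1}).
\]
By \ref{U3}, the $j$-th term on the right has norm $O(2^{-j})$. Hence
\begin{equation}\label{eq:partial}
\sum_{m=n}^lt_mq_m^{1/2}\approx_nU_n(g_{l+1}-g_n).
\end{equation}
In particular the partial sums of $\sum_mt_mq_m^{1/2}$ are bounded. For fixed $k$, both $q_m^{1/2}e_k$ and $e_k^Bt_m$ vanish for large $m$. So the series converges strictly to some $v\in\cM(L)$.

If $a\in A_{n+2}$ is a contraction, then $g_na=0$, and \eqref{eq:partial} gives $va\approx_nU_na$. By \ref{U1} and Corollary~\ref{cor:lift}(2), every null sequence of contractions $(a_j)$ in $A$ satisfies
\begin{equation}\label{eq:v}
va_j\approx_nU_na_j\approx_n\varphi(a_j)U_n\qquad\text{for all large }j.
\end{equation}

Let $x\in\cM(A)$ and $y\in\cM(B)$ be contractions with $\Phi(\pi_A(x))=\pi_B(y)$. The sequence $(xa_j)$ is null as well. For large $j$, \eqref{eq:v} gives
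\[
(vx-yv)a_j\approx_n(\varphi(xa_j)-y\varphi(a_j))U_n.
\]
As $n$ is arbitrary, Corollary~\ref{cor:lift}(3) shows that $\norm{(vx-yv)a_j}\to0$. Apply this to all sequences $a_j=e_{k_j}-e_j$ with $k_j\geq j$. We obtain $\norm{(vx-yv)(1-e_j)}\to0$, and so $vx-yv\in L$.

Similarly, \eqref{eq:v} and \ref{U2} give $\norm{a_j^*(v^*v-1)a_j}\to0$ for null sequences, whence $v^*v-1_{\cM(A)}\in A$.

Thus $\bar v=\pi_L(v)$ satisfies $\bar v^*\bar v=1_{\cQ(A)}$ and $\bar vx=\Phi(x)\bar v$ for all $x\in\cQ(A)$. For $x=\Phi^{-1}(1_{\cQ(B)}-\bar v\bar v^*)$ this reads $\bar vx=0$, so $x=0$. Therefore $\bar v\bar v^*=1_{\cQ(B)}$ and $\Phi=\Ad\bar v$.

It remains to verify Definition~\ref{def:trivial}. Let $g\colon[0,\infty)\to[0,1]$ be continuous, with $g=0$ on $[0,1/2]$ and $g(1)=1$. Let $h$ be continuous on $[0,\infty)$ with $h(s)=s^{-1/2}$ for $s\geq1/2$. Put
\[
a=g(v^*v)\in\cM(A),\qquad b=g(vv^*)\in\cM(B),\qquad w=vh(v^*v)\in\cM(L).
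\]
Then $1-a\in A$ and $1-b\in B$. Moreover $w^*wa=a$, $ww^*b=b$ and $wa=bw$. So $\Ad w$ is a strictly continuous isomorphism $\overline{a\cM(A)a}\to\overline{b\cM(B)b}$ with inverse $\Ad w^*$, and it carries $\overline{aAa}$ onto $\overline{bBb}$. It lifts $\Phi$ because $\pi_L(w)=\bar v$.
\end{proof}

\section{Sakai's question}\label{S.sakai}

\begin{proof}[Proof of Theorem~\ref{thm:sakai}]
Vignati proved in \cite{V} that, under $\OCA$ and $\MA$, every isomorphism between coronas of separable \cstar-algebras is Borel. Theorem~\ref{thm:precise} then gives the first assertion, and shows that (1) implies (2). Conversely, in the situation of (2) the coronas of $A$ and $B$ are the corners of $\cQ(L)$ cut by two equivalent projections, so they are isomorphic.

If (1) holds, algebraic triviality gives $\overline{aAa}\cong\overline{bBb}$. These hereditary subalgebras are nonzero, hence full. By Brown's theorem (\cite{Br}), a full hereditary subalgebra of a separable \cstar-algebra is stably isomorphic to it. Therefore $A\otimes\cK\cong B\otimes\cK$.
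\end{proof}

Under these axioms, the corona of a simple separable nonunital algebra thus remembers every invariant of stable isomorphism. For instance, it is isomorphic to the Calkin algebra only if the algebra is $\cK$.

Stable isomorphism cannot be improved to isomorphism. The following example is elementary, and we claim no novelty for it.

\begin{example}\label{ex}
Let $\tau$ be the standard trace on $M_{2^\infty}\otimes\cK$. Choose projections $r_0<r_1<\cdots$ with $\tau(r_0)=1$ and $\sup_n\tau(r_n)=3$. Let $A$ be the hereditary subalgebra they generate, and let $B=(1-r_0)A(1-r_0)$. Both algebras are simple, separable and nonunital, and $\cQ(A)\cong\cQ(B)$ because $r_0\in A$.

Each algebra has a unique tracial state. Its range on $K_0$ is $\frac13\mathbb Z[\frac12]$ for $A$ and $\mathbb Z[\frac12]$ for $B$. Hence $A\not\cong B$.
\end{example}

Under $\CH$ the corona of a simple separable nonunital algebra has $2^{2^{\aleph_0}}$ automorphisms (\cite[Theorem 1.4]{CF}), while only $2^{\aleph_0}$ of them can be algebraically trivial. Combined with Theorem~\ref{thm:sakai}, this gives the following.

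\begin{corollary}
For a simple separable nonunital \cstar-algebra $A$, the assertion that all automorphisms of $\cQ(A)$ are algebraically trivial is independent of $\ZFC$.\qed
\end{corollary}

\begin{remark}\label{rem:input}
Theorem~\ref{thm:KK} enters only through Lemma~\ref{lem:dist}. We applied that lemma to representations of tails of $A$ and $B$, and to the properly infinite von Neumann algebras $1_k\otimes D'$. The inequality is known, with a universal constant, for properly infinite von Neumann algebras (\cite{Ch77}), for nuclear \cstar-algebras (\cite{Ch80}), and for $\mathcal Z$-stable ones (\cite{PTWW}). Nuclearity and $\mathcal Z$-stability pass to hereditary subalgebras. So our results do not depend on \cite{OAI} when each of $A$ and $B$ is nuclear or $\mathcal Z$-stable.
\end{remark}

Some set-theoretic hypothesis is necessary for the triviality of all isomorphisms. We do not know whether one is necessary for the last assertion of Theorem~\ref{thm:sakai}. By Theorem~\ref{thm:borel}, a positive answer to the following question would require an isomorphism that is not Borel.

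\begin{question}
Is it consistent with $\ZFC$ that two simple separable nonunital \cstar-algebras have isomorphic coronas without being stably isomorphic?
\end{question}

\begin{thebibliography}{99}

\bibitem{AAP} C. A. Akemann, J. Anderson, and G. K. Pedersen, \emph{Excising states of \cstar-algebras}, Canad. J. Math. \textbf{38} (1986), 1239--1260.

\bibitem{AFT} V. Alekseev, I. Farah, and A. Thom, \emph{Ulam stability for classes of nuclear \cstar-algebras}, arXiv:2606.03757.

\bibitem{Br} L. G. Brown, \emph{Stable isomorphism of hereditary subalgebras of \cstar-algebras}, Pacific J. Math. \textbf{71} (1977), 335--348.

\bibitem{CCSSWW} J. Cameron, E. Christensen, A. M. Sinclair, R. R. Smith, S. White, and A. D. Wiggins, \emph{A remark on the similarity and perturbation problems}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{35} (2013), 70--76.

\bibitem{Ch77} E. Christensen, \emph{Perturbations of operator algebras II}, Indiana Univ. Math. J. \textbf{26} (1977), 891--904.

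\bibitem{Ch80} E. Christensen, \emph{Near inclusions of \cstar-algebras}, Acta Math. \textbf{144} (1980), 249--265.

\bibitem{CF} S. Coskey and I. Farah, \emph{Automorphisms of corona algebras, and group cohomology}, Trans. Amer. Math. Soc. \textbf{366} (2014), 3611--3630.

\bibitem{DOT} M. De Chiffre, N. Ozawa, and A. Thom, \emph{Operator algebraic approach to inverse and stability theorems for amenable groups}, Mathematika \textbf{65} (2019), 98--118.

\bibitem{Ell} G. A. Elliott, \emph{Derivations of matroid \cstar-algebras. II}, Ann. of Math. (2) \textbf{100} (1974), 407--422.

\bibitem{Fa00} I. Farah, \emph{Analytic quotients: theory of liftings for quotients over analytic ideals on the integers}, Mem. Amer. Math. Soc. \textbf{148} (2000), no.~702.

\bibitem{Fa11} I. Farah, \emph{All automorphisms of the Calkin algebra are inner}, Ann. of Math. (2) \textbf{173} (2011), 619--661.

\bibitem{Fa26} I. Farah, \emph{Automorphisms of the Calkin algebra preserve the Fredholm index}, arXiv:2612.19007.

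\bibitem{Survey} I. Farah, S. Ghasemi, A. Vaccaro, and A. Vignati, \emph{Corona rigidity}, Bull. Symb. Log. \textbf{31} (2025), 195--287.

\bibitem{FS} I. Farah and G. Szab\'o, \emph{Coronas and strongly self-absorbing \cstar-algebras}, arXiv:2411.02274.

\bibitem{KR} R. V. Kadison and J. R. Ringrose, \emph{Derivations and automorphisms of operator algebras}, Comm. Math. Phys. \textbf{4} (1967), 32--63.

\bibitem{Ka} D. Kazhdan, \emph{On $\varepsilon$-representations}, Israel J. Math. \textbf{43} (1982), 315--323.

\bibitem{Ke} A. S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics, vol. 156, Springer, 1995.

\bibitem{Ki} E. Kirchberg, \emph{The derivation problem and the similarity problem are equivalent}, J. Operator Theory \textbf{36} (1996), 59--62.

\bibitem{MV} P. McKenney and A. Vignati, \emph{Forcing axioms and coronas of \cstar-algebras}, J. Math. Log. \textbf{21} (2021), Paper No. 2150006.

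\bibitem{OAI} OpenAI, \emph{Universal strong Kadison--Kastler stability}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{PTWW} F. Perera, A. Toms, S. White, and W. Winter, \emph{The Cuntz semigroup and stability of close \cstar-algebras}, Anal. PDE \textbf{7} (2014), 929--952.

\bibitem{V} A. Vignati, \emph{Rigidity conjectures for continuous quotients}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{55} (2022), 1687--1738.

\bibitem{VY} A. Vignati and D. Yilmaz, \emph{The noncommutative weak Extension Principle}, arXiv preprint, November 2025.

\end{thebibliography}
\end{document}
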